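# No logarithm at the critical dimension: sharp Wasserstein rates for empirical measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fournier and Guillin bounded $\mathbb E\,W_p^p(\mu_n,\mu)$ by $n^{-1/2}\log(1+n)$ in the critical case $p=d/2$, and asked whether the logarithm can be replaced by its square root for general measures. We show that for every $d\ge3$ it can be removed altogether. As a consequence, the plug-in estimator of the quadratic transport cost in dimension four has the parametric rate. The main tool is a smoothing inequality whose bandwidth varies in space. It also extends Rio's inequality between Wasserstein and Zolotarev distances to all orders and dimensions, with the optimal dependence on the dimension.

## 1. Introduction

### Previous results

Let $\mu_n$ be the empirical measure of $n$ independent samples from a probability measure $\mu$ on $\mathbb R^d$, and let $p\ge1$. For $\mu$ supported in the unit ball, Fournier and Guillin [FG], building on [DSS], proved

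$$
\mathbb E\,W_p^p(\mu_n,\mu)\le C_{p,d}
\begin{cases}
n^{-1/2}, & d<2p,\\
n^{-1/2}\log(1+n), & d=2p,\\
n^{-p/d}, & d>2p.
\end{cases}
$$

The first and third rates are optimal. They proposed replacing the logarithm by its square root when $d=2p$, adding that "it is however not clear it is feasible in full generality".

For $(p,d)=(1,2)$ the worst-case rate is indeed $\sqrt{\log n/n}$ [AKT, T]. For $d=2p\ge3$, the known lower bound is $n^{-1/2}$, and this is the true rate for the uniform law on a cube [GT]. For general measures the factor $\log n$ remains in later bounds, including [F] and [Z, Remark 2.2]. When $d=4$, the inequality of [BB] offers a route to $\sqrt{\log n}$ through Fourier bounds for Zolotarev distances [BL]. To my knowledge, no general bound of order $n^{-1/2}$ was known in any critical case.

The same gap occurs in estimating transport costs. For compactly supported measures on $\mathbb R^4$, Chizat et al. [C+] proved

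$$\mathbb E\,|W_2^2(\mu_n,\nu_n)-W_2^2(\mu,\nu)|\lesssim n^{-1/2}\log n .$$

A logarithm is still present at $d=4$ in [HSM] and [KW].

### New results

Write $\mathcal P_p$ for the probability measures on $\mathbb R^d$ with finite $p$-th moment, and put $H_\mu(t)=\mu(|x|>t)$.

**Theorem 1.** *Let $d\ge3$ and $p=d/2$. For all $\mu\in\mathcal P_p$ and $n\ge1$,*

$$
\mathbb E\,W_p^p(\mu_n,\mu)\le C_d\int_0^\infty t^{p-1}\min\Big\{H_\mu(t),\sqrt{H_\mu(t)/n}\Big\}\,dt. \tag{1.1}
$$

*If $\mu$ is supported in the unit ball, then $\mathbb E\,W_p^p(\mu_n,\mu)\le C_dn^{-1/2}$ and, for all $x>0$,*

$$
\mathbb P\big(W_p^p(\mu_n,\mu)\ge C_dn^{-1/2}+x\big)\le\exp(-2^{1-d}nx^2). \tag{1.2}
$$

By Markov's inequality, (1.1) gives the rate $n^{-1/2}$ whenever $\mu$ has a moment of order greater than $d$. A two-point measure shows that this rate is optimal. Thus, among all $p\ge1$ and $d\ge1$, the pair $(1,2)$ is the only one whose worst-case rate on a ball contains a logarithm.

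**Theorem 2.** *Let $d=4$ and $\Lambda(\mu)=\int_0^\infty t\sqrt{H_\mu(t)}\,dt$. If $\Lambda(\mu)$ and $\Lambda(\nu)$ are finite, then for independent samples of sizes $n$ and $n'$,*

$$
\mathbb E\,\big|W_2^2(\mu_n,\nu_{n'})-W_2^2(\mu,\nu)\big|\le C\big(\Lambda(\mu)+\Lambda(\nu)\big)\big(n^{-1/2}+n'^{-1/2}\big),
$$

*where $C$ is an absolute constant.*

No estimator has a better worst-case rate, because the problem contains the estimation of a Bernoulli parameter (take one measure to be $\delta_0$).

For the last result, write $p=\ell+\alpha$ with $\ell$ an integer and $0<\alpha\le1$. The Zolotarev distance is

$$
\zeta_p(\mu,\nu)=\sup\Big\{\int f\,d(\mu-\nu):\ \|\nabla^\ell f(x)-\nabla^\ell f(y)\|\le|x-y|^\alpha\ \text{ for all }x,y\Big\},
$$

where $\|\cdot\|$ is the operator norm of a multilinear form.

Rio [R] proved $W_p^p\le C_p\zeta_p$ for $d=1$. Bołbotowski and Bouchitté [BB] proved $W_2^2\le4\zeta_2$ in every dimension. For non-integer $p$, a version with a dimension-dependent constant can be extracted by duality from Zighem's Besov inequality [Z]. What is new below is the case of integers $p\ge3$ with $d\ge2$, and the sharp order of the constant.

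**Theorem 3.** *For all $p\ge1$, $d\ge1$ and $\mu,\nu\in\mathcal P_p$,*

$$W_p^p(\mu,\nu)\le C_p\,d^{(p-2)_+/2}\,\zeta_p(\mu,\nu).$$

*For every $p$ and $d$, the best constant in front of $\zeta_p$ is at least $d^{(p-2)_+/2}$.*

### Method

Part of our argument resembles the proof of the inversion inequality of Rousseau and Scricciolo [RS, Theorem 3.2] for $W_1$ deconvolution. They smooth with a higher-order kernel, pay a power of the bandwidth as bias, and split the smoothed difference by frequency. On the high-frequency part they gain one derivative from the Lipschitz structure of $W_1$.

We work with $W_p^p$, letting the transport problem choose a bandwidth $\rho(w)$ at each point $w$. For $p>1$, only frequencies near $1/\rho(w)$ matter at $w$, in place of all $\log n$ frequency bands. The bandwidth depends on the sample. We remove this dependence by an absorption argument and a square-function estimate.

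We use two standard theorems.

**Kantorovich duality** [V, Theorem 5.10]. For $\mu,\nu\in\mathcal P_p$ there are an optimal coupling $\pi$, Borel sets $\mathcal X,\mathcal Y$ with $\mu(\mathcal X)=\nu(\mathcal Y)=1$, and real Borel functions $\varphi,\psi$ on these sets, such that

$$
\Delta(x,y):=|x-y|^p-\varphi(x)+\psi(y)\ge0\quad\text{on }\mathcal X\times\mathcal Y, \tag{1.3}
$$

and $\pi$ is concentrated on $\Gamma=\{\Delta=0\}$.

**Weak-type Littlewood–Paley inequality** [G, Theorem 6.1.2]. Let $\Theta\in C_c^\infty(\mathbb R^d)$ have integral zero, and let $\Theta_k=2^{kd}\Theta(2^k\cdot)$. Then for $F\in L^1$ and $s>0$,

$$
\Big|\Big\{\Big(\sum_k|\Theta_k*F|^2\Big)^{1/2}>s\Big\}\Big|\le C_\Theta\|F\|_1/s. \tag{1.4}
$$

For finite sums this extends, by mollification, to probability measures in place of $F$. The constant does not depend on the number of terms.

All balls $B(z,t)$ below are closed.

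## 2. A smoothing inequality with variable bandwidth

Fix an integer $m\ge2$ and put $a_k=d^{(k-2)_+/2}$. Note that $a_ia_{k-i}\le a_k$ for $0\le i\le k$. In this section, constants depend only on $p$ and $m$.

**Proposition 4.** *Let $p\ge1$, $\mu,\nu\in\mathcal P_p$ and $h>0$. There are $f\in C^\infty(\mathbb R^d)$ and a $1$-Lipschitz function $\rho:\mathbb R^d\to[h,\infty)$ such that*

$$W_p^p(\mu,\nu)\le h^p+\int f\,d(\mu-\nu), \tag{2.1}$$

$$\|\nabla^kf\|\le C\,a_k\,\rho^{\,p-k}\quad\text{pointwise, for }1\le k\le m, \tag{2.2}$$

$$\|\rho\|_{L^p(\mu)}\le W_p(\mu,\nu)+h. \tag{2.3}$$

The proof inserts a smooth function between two envelopes, as Ilmanen's lemma [I] does in the quadratic case, using a Whitney-type partition of unity. We first need a local form of Lasry–Lions regularization [LL].

**Lemma 5.** *For $t,L>0$ there is a map $S=S_{t,L}:C(\mathbb R^d)\to C^\infty(\mathbb R^d)$ with the following properties at every $z$.*

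*(a) $\min_{B(z,3t)}G\le SG(z)\le\max_{B(z,3t)}G$.*

*(b) If $G$ is $L$-Lipschitz on $B(z,3t)$, then $\|\nabla^kSG(z)\|\le C a_kLt^{1-k}$ for $1\le k\le m$.*

*Proof.* By scaling, assume $t=L=1$. Fix a real $b\in C_c^\infty(-1,1)$ with $\int b^2=1$. Let $s=1/(2m\sqrt d)$, and set

$$\beta(x)=\prod_{i=1}^d s^{-1/2}b(x_i/s),\qquad\kappa=\beta^2.$$

Then $\kappa$ is a probability density supported in $B(0,1/(2m))$. The partial derivatives of $\beta$ are orthogonal in $L^2$, since $\int bb'=0$. Hence, for any unit vector $e$,

$$\|\partial_e\kappa\|_1\le2\|\beta\|_2\|\partial_e\beta\|_2=2\|b'\|_2/s\le C\sqrt d. \tag{2.4}$$

Define

$$
I_-G(x)=\min_{|y-x|\le1}\big[G(y)+\tfrac12|x-y|^2\big],\qquad
I_+G(x)=\max_{|y-x|\le1/2}\big[G(y)-|x-y|^2\big],
$$

and $SG=\kappa^{*m}*(I_+I_-G)$. Each of the three operations returns a value between the minimum and maximum of its input on a ball, of radius $1$, $1/2$ and $1/2$ respectively. This proves (a).

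The values of $SG$ on $B(z,1)$ depend only on those of $G$ on $B(z,3)$. By Lipschitz extension, we may therefore assume in (b) that $G$ is globally $1$-Lipschitz. The constraints on $y$ can then be dropped, because beyond them the penalty has slope at least $1$. So $I_-G$ and $F=I_+I_-G$ are $1$-Lipschitz.

Now $I_-G(y)-|y|^2/2$ is concave and $F(x)+|x|^2$ is convex, being an infimum and a supremum of affine functions. Also

$$F(x)-|x|^2=\sup_y\big[I_-G(y)-\tfrac12|y|^2-\tfrac12|y-2x|^2\big]$$

is concave, because the bracket is jointly concave in $(x,y)$. Thus $\|\nabla(\kappa*F)\|\le1$ and $\|\nabla^2(\kappa*F)\|\le2$. For $k>2$, put each of the remaining $k-2$ derivatives on a separate factor $\kappa$ and use (2.4). ∎

*Proof of Proposition 4.* **Step 1: the bandwidth.** With $\Delta$ as in (1.3), set

$$
M(x,y,z)=\max\{\Delta(x,y)^{1/p},|x-z|,|y-z|\},\qquad r(z)=\inf_{\mathcal X\times\mathcal Y}M(\cdot,\cdot,z),\qquad\rho=r+h.
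$$

The function $r$ is $1$-Lipschitz, and $r(x)\le|x-y|$ for $(x,y)\in\Gamma$. This gives (2.3).

**Step 2: two envelopes.** Put $A=2^p$ and

$$
u(z)=\sup_{x\in\mathcal X}\big[\varphi(x)-A|x-z|^p\big],\qquad v(z)=\inf_{y\in\mathcal Y}\big[\psi(y)+A|y-z|^p\big].
$$

The second bracket minus the first equals

$$\Delta(x,y)-|x-y|^p+A\big(|x-z|^p+|y-z|^p\big).$$

Since $|x-y|^p\le2^{p-1}(|x-z|^p+|y-z|^p)$, this quantity lies between $M^p$ and $(1+2A)M^p$. So $u$ and $v$ are finite, and

$$r^p\le v-u\le(1+2A)r^p. \tag{2.5}$$

If $x_k,y_k$ are optimizing sequences for $u(z),v(z)$, the same comparison gives $\limsup_k M(x_k,y_k,z)\le Cr(z)$. Using these points as competitors at another point $w$, we get

$$\max\{u(z)-u(w),\ v(w)-v(z)\}\le C\,(r(z)+|z-w|)^{p-1}|z-w|.$$

Exchange $z$ and $w$, and use $r(w)\le r(z)+|z-w|$. It follows that $g=(u+v)/2$ satisfies

$$|g(z)-g(w)|\le C\,(r(z)+|z-w|)^{p-1}|z-w|. \tag{2.6}$$

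It now suffices to construct a smooth $f$ satisfying (2.2) and

$$|f-g|\le2^{-p}\rho^p. \tag{2.7}$$

Indeed, $2^{-p}\rho^p\le(r^p+h^p)/2$, so (2.5) and (2.7) give $u-h^p/2\le f\le v+h^p/2$. Since $u\ge\varphi$ on $\mathcal X$ and $v\le\psi$ on $\mathcal Y$,

$$f(x)-f(y)\ge\varphi(x)-\psi(y)-h^p=|x-y|^p-h^p\quad\text{on }\Gamma.$$

By (2.2), $f(z)=O(1+|z|^p)$. Integrating against $\pi$ therefore gives (2.1).

**Step 3: gluing.** Let $s_j=2^j$ for $j\in\mathbb Z$. Let $\theta$ equal $1$ on $(-\infty,5/4]$ and $0$ on $[7/4,\infty)$, and be affine in between. Set

$$\chi_j=S_{s_j/12,\;2/s_j}\big[\theta(\rho/s_j)\big].$$

By Lemma 5, $\chi_j$ takes values in $[0,1]$, equals $1$ on $\{\rho\le s_j\}$, and vanishes on $\{\rho\ge2s_j\}$. So the functions $\eta_j=\chi_j-\chi_{j-1}$ form a nonnegative, locally finite partition of unity, with

$$\operatorname{supp}\eta_j\subset U_j:=\{s_j/2\le\rho\le2s_j\},\qquad\|\nabla^k\eta_j\|\le Ca_ks_j^{-k}\quad(0\le k\le m).$$

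Each point lies in at most three of the sets $U_j$.

By (2.6), there is $C_1$ such that $g$ is $C_1s_j^{p-1}$-Lipschitz on $B(z,s_j)$ for every $z\in U_j$. Choose $\varepsilon\in(0,1/3]$ with $3C_1\varepsilon\le4^{-p}$, and put $g_j=S_{\varepsilon s_j,\;C_1s_j^{p-1}}\,g$. On $U_j$, Lemma 5 gives

$$|g_j-g|\le4^{-p}s_j^p\le2^{-p}\rho^p,\qquad\|\nabla^kg_j\|\le Ca_ks_j^{p-k}\quad(1\le k\le m).$$

Then $f=\sum_j\eta_jg_j$ satisfies (2.7). To obtain (2.2) at a point $z$, apply Leibniz's rule to $f-g(z)=\sum_j\eta_j\,(g_j-g(z))$, with $g(z)$ held constant, and use $a_ia_{k-i}\le a_k$. ∎

## 3. Proof of Theorem 1 on the unit ball

Let $d\ge3$ and $p=d/2$, and let $\mu$ be supported in $B(0,1)$. We prove $\mathbb E\,W^p\lesssim n^{-1/2}$, where $W=W_p(\mu,\mu_n)$. Implicit constants depend only on $d$.

**Notation.** Put $\sigma=\mu-\mu_n$, $\Omega=B(0,3)$ and $t_j=2^{-j}$. Let $J\ge0$ be the largest integer with $2^{Jd}\le n$, and let $e_j=1/(nt_j^d)$ for $0\le j\le J$. Since $d=2p$,

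$$t_J^p\asymp n^{-1/2},\qquad t_j^p\sqrt{e_j}=n^{-1/2},\qquad e_j\le2^{-(J-j)d}. \tag{3.1}$$

Fix two kernels in $C_c^\infty(\mathbb R^d)$:

- $K$ is even, is supported in $B(0,1/2)$, has integral $1$, and has vanishing moments of orders $1,\dots,d-1$.
- $P$ is nonnegative, is supported in $B(0,3)$, and satisfies $P\ge1$ on $B(0,2)$.

Write $K_j=t_j^{-d}K(\cdot/t_j)$ and $P_j=t_j^{-d}P(\cdot/t_j)$. Define the positive, non-random functions

$$D_j=P_j*\mu+e_j\qquad(0\le j\le J).$$

Steps 1–3 concern a fixed realization of the sample. Let $f$ and $\rho$ be given by Proposition 4 with $\nu=\mu_n$, $m=d$ and $h=6t_J$. Since $\sigma$ has total mass zero, we may assume $f(0)=0$.

**Step 1: the local scale.** By (2.3), some point of the unit ball has $\rho\le W+h\le8$. Hence $\rho\le12$ on $\Omega$, and by (2.2), $|f|\lesssim1$ on $\Omega$.

For $w\in\Omega$, let $i(w)$ be the smallest $i\in\{0,\dots,J\}$ with $6t_i\le\rho(w)$. It exists because $\rho\ge h$, and it satisfies

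$$6t_{i(w)}\le\rho(w)\le12t_{i(w)}. \tag{3.2}$$

We claim that

$$\int_\Omega t_{i(w)}^p\,D_{i(w)}(w)\,dw\lesssim W^p+n^{-1/2}. \tag{3.3}$$

If $|x-w|\le3t_{i(w)}$, then $|x-w|\le\rho(w)/2$. It follows that $|x-w|\le\rho(x)$ and $t_{i(w)}\asymp\rho(x)$. By Fubini's theorem and (2.3),

$$
\int_\Omega t_{i(w)}^p\,(P_{i(w)}*\mu)(w)\,dw
\lesssim\int\!\!\int_{B(x,\rho(x))}\rho(x)^{p-d}\,dw\,d\mu(x)
\lesssim\int\rho^p\,d\mu\lesssim W^p+h^p.
$$

By (3.1), $h^p\lesssim n^{-1/2}$ and $t_i^pe_i\le n^{-1/2}$. This proves (3.3).

**Step 2: splitting by frequency.** For $j\ge1$ put $\Psi_j=K_j-K_{j-1}$ and $\Phi_j=K_j+K_{j-1}$. These kernels are even, supported in $B(0,t_j)$, and bounded by $Ct_j^{-d}$. Moreover,

$$K_J*K_J=K_0*K_0+\sum_{j=1}^J\Psi_j*\Phi_j.$$

Convolution with $K_J*K_J$ preserves polynomials of degree less than $d$. Taylor's formula and (2.2) give

$$|f-K_J*K_J*f|\lesssim t_J^dh^{p-d}\lesssim n^{-1/2}.$$

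Using (2.1) and the bound $|f|\lesssim1$ on $\Omega$, we get

$$W^p\lesssim n^{-1/2}+\|K_0*\sigma\|_1+\sum_{j=1}^J\int|\Psi_j*f|\,|\Phi_j*\sigma|\,dz. \tag{3.4}$$

Let $\omega(s)=\min(s,1/s)^{1/2}$. We claim that

$$|\Psi_j*f(z)|\lesssim t_j^{p-d}\int_{B(z,t_j)}\omega\big(\rho(w)/t_j\big)\,dw. \tag{3.5}$$

Suppose first that $\rho(z)\ge2t_j$. Then $\rho\asymp\rho(z)$ and $\rho\ge t_j$ on $B(z,t_j)$. Since $\Psi_j$ annihilates polynomials of degree less than $d$,

$$|\Psi_j*f(z)|\lesssim t_j^d\rho(z)^{p-d}=t_j^p\,(t_j/\rho(z))^{d-p}.$$

This gives (3.5), because $d-p\ge1/2$.

Suppose instead that $\rho(z)<2t_j$. Then $\rho\le3t_j$ on the ball. Since $\int\Psi_j=0$, the $L^1$ Poincaré inequality gives

$$|\Psi_j*f(z)|\lesssim t_j^{1-d}\int_{B(z,t_j)}|\nabla f|\lesssim t_j^{p-d}\int_{B(z,t_j)}(\rho/t_j)^{p-1}.$$

This gives (3.5), because $p-1\ge1/2$. This is the step that fails for $(p,d)=(1,2)$.

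Define the normalized fluctuations

$$Z_j(w)=\frac1{\sqrt{e_jD_j(w)}}\cdot\frac1{|B(w,t_j)|}\int_{B(w,t_j)}|\Phi_j*\sigma(z)|\,dz.$$

They vanish outside $\Omega$. By (3.2), $\omega(\rho(w)/t_j)\lesssim2^{-|i(w)-j|/2}$ on $\Omega$. Insert (3.5) in (3.4), exchange the integrals, and use $t_j^p\sqrt{e_j}=n^{-1/2}$. This yields

$$
W^p\lesssim n^{-1/2}+\|K_0*\sigma\|_1+n^{-1/2}\int_\Omega\sum_{j=1}^J2^{-|i(w)-j|/2}\sqrt{D_j(w)}\,Z_j(w)\,dw. \tag{3.6}
$$

**Step 3: absorption.** For each fixed $i\in\{0,\dots,J\}$, define functions of $w$ by

$$T_i=\sum_{j=1}^J2^{-|i-j|/2}Z_j,\qquad R_i=\sum_{j=1}^J2^{-|i-j|/2}\,|D_j-D_i|^{1/2}Z_j.$$

We have $\sqrt{D_j}\le\sqrt{D_i}+|D_j-D_i|^{1/2}$. So for any $\varepsilon>0$,

$$
n^{-1/2}\sum_{j=1}^J2^{-|i-j|/2}\sqrt{D_j}\,Z_j
\le\frac{\sqrt{D_i}\,T_i+R_i}{\sqrt n}
\le\varepsilon\,t_i^pD_i+\frac{T_i^2}{4\varepsilon nt_i^p}+\frac{R_i}{\sqrt n}.
$$

Apply this in (3.6) with $i=i(w)$. By (3.3), the first term contributes at most $C\varepsilon(W^p+n^{-1/2})$. Choose $\varepsilon=\varepsilon(d)$ with $C\varepsilon\le1/2$, and move $W^p/2$ to the left side. Bounding the other two terms by sums over all $i$, we obtain

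$$
W^p\lesssim n^{-1/2}+\|K_0*\sigma\|_1+\int_\Omega\sum_{i=0}^J\frac{T_i^2}{nt_i^p}\,dw+\frac1{\sqrt n}\int_\Omega\Big(\sum_{i=0}^JR_i^4\Big)^{1/4}dw. \tag{3.7}
$$

This holds for every realization. Neither $f$ nor $\rho$ appears in it, so no measurable selection is needed.

**Step 4: expectations.** The function $K_0*\sigma$ is supported in $\Omega$. At each point it is centered with variance at most $\|K\|_\infty^2/n$. Hence $\mathbb E\|K_0*\sigma\|_1\lesssim n^{-1/2}$.

Fix $w$ and $z\in B(w,t_j)$, and let $\xi=\Phi_j(z-X)$ with $X\sim\mu$. For $k=2,4$,

$$\mathbb E\,\xi^k\lesssim t_j^{-kd}\mu(B(w,2t_j))\le t_j^{-(k-1)d}D_j(w).$$

Expanding the fourth moment of a centered i.i.d. average, and using $e_j\le D_j$, gives

$$
\mathbb E|\Phi_j*\sigma(z)|^4\lesssim\frac{(\mathbb E\xi^2)^2}{n^2}+\frac{\mathbb E\xi^4}{n^3}
\lesssim e_j^2D_j(w)^2+e_j^3D_j(w)\le2e_j^2D_j(w)^2.
$$

By Jensen's inequality,

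$$\mathbb E\,Z_j(w)^4\lesssim1. \tag{3.8}$$

Minkowski's inequality then gives $\mathbb E\,T_i^2\lesssim1$. So the third term of (3.7) has expectation at most

$$C\sum_{i=0}^J\frac1{nt_i^p}\lesssim\frac1{nt_J^p}\lesssim n^{-1/2}.$$

For the last term, put $\delta_k=|D_k-D_{k-1}|$ for $1\le k\le J$. These functions are non-random, and

$$|D_j-D_i|^{1/2}\le\sum_{k:\,|k-i|\le|j-i|}\delta_k^{1/2}.$$

By Minkowski's inequality and (3.8),

$$(\mathbb E\,R_i^4)^{1/4}\lesssim\sum_{k=1}^J\delta_k^{1/2}\sum_{j:\,|j-i|\ge|k-i|}2^{-|i-j|/2}\lesssim\sum_{k=1}^J2^{-|i-k|/2}\delta_k^{1/2}.$$

Young's convolution inequality on $\ell^4(\mathbb Z)$, together with $\sum_ke_k^2\lesssim1$, now gives

$$\sum_{i=0}^J\mathbb E\,R_i^4\lesssim\sum_{k=1}^J\delta_k^2\lesssim1+Q^2,\qquad Q:=\Big(\sum_{k=1}^J|(P_k-P_{k-1})*\mu|^2\Big)^{1/2}.$$

Apply (1.4) with $\Theta=P-2^{-d}P(\cdot/2)$. It gives $|\{Q>s\}|\lesssim1/s$, uniformly in $J$ and $\mu$. Therefore, by Jensen's inequality,

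$$
\mathbb E\int_\Omega\Big(\sum_iR_i^4\Big)^{1/4}dw\lesssim\int_\Omega(1+\sqrt Q)\,dw\lesssim1+\int_1^\infty|\{Q>s^2\}|\,ds\lesssim1.
$$

Every term in (3.7) thus has expectation $O(n^{-1/2})$, and

$$\mathbb E\,W_p^p(\mu_n,\mu)\le C_d\,n^{-1/2}. \tag{3.9}$$

## 4. End of the proof of Theorem 1

On the unit ball, changing one sample point changes $W_p^p(\mu_n,\mu)$ by at most $2^p/n$. McDiarmid's inequality and (3.9) give (1.2), since $4^p=2^d$.

For (1.1) we use the shell decomposition of [DSS, FG]. For $k\in\mathbb Z$ let $A_k=\{2^{k-1}<|x|\le2^k\}$. Put $m_k=\mu(A_k)$ and $N_k=n\mu_n(A_k)$. Let $\mu^k$ and $\mu_n^k$ be the normalized restrictions of $\mu$ and $\mu_n$ to $A_k$.

In each shell, transport the mass $\min(m_k,N_k/n)$ by an optimal coupling of $\mu_n^k$ and $\mu^k$. Couple all the remaining mass arbitrarily, and bound its cost using $|x-y|^p\le2^{p-1}(|x|^p+|y|^p)$. This gives

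$$
W_p^p(\mu_n,\mu)\le\sum_{k:\,N_k>0}\frac{N_k}n\,W_p^p(\mu_n^k,\mu^k)+2^{p-1}\sum_k2^{kp}\Big|\frac{N_k}n-m_k\Big|.
$$

Given $N_k$, the sample points in $A_k$ are i.i.d. with law $\mu^k$. By (3.9) and scaling, the $k$-th term of the first sum has expectation at most $C_d2^{kp}\,\mathbb E\sqrt{N_k}/n$.

Since $N_k$ is binomial with mean $nm_k$, both $\mathbb E\sqrt{N_k}/n$ and $\mathbb E|N_k/n-m_k|$ are at most $2\min\{m_k,\sqrt{m_k/n}\}$. Hence

$$\mathbb E\,W_p^p(\mu_n,\mu)\lesssim\sum_k2^{kp}\min\{m_k,\sqrt{m_k/n}\}.$$

Finally, $m_k\le H_\mu(t)$ for $t\in[2^{k-2},2^{k-1}]$, and the integral of $t^{p-1}$ over this interval is comparable to $2^{kp}$. This proves (1.1). ∎

## 5. Proof of Theorem 2

We reduce to Theorem 1 using Minty's parametrization $(x,y)\mapsto x+y$ of a monotone set [M]. Take $\pi,\varphi,\psi,\Delta,\Gamma$ from (1.3) with $p=2$, and put $L=\Lambda(\mu)+\Lambda(\nu)$. For $(x,y),(x',y')\in\Gamma$,

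$$
0\le\Delta(x,y')\le\Delta(x,y')+\Delta(x',y)=2(x-x')\cdot(y-y')\le\tfrac12\big|(x+y)-(x'+y')\big|^2. \tag{5.1}
$$

Let $(X_i,Y_i)_{i\le n}$ and $(X_j',Y_j')_{j\le n'}$ be independent pairs with law $\pi$. Realize $\mu_n$ from the $X_i$ and $\nu_{n'}$ from the $Y_j'$. Let $\lambda$ be the law of $X_1+Y_1$. Let $\lambda_n$ and $\lambda'_{n'}$ be the empirical measures of the sums $X_i+Y_i$ and $X_j'+Y_j'$.

By the definition of $\Delta$,

$$W_2^2(\mu_n,\nu_{n'})=\int\varphi\,d\mu_n-\int\psi\,d\nu_{n'}+\min_\gamma\sum_{i,j}\gamma_{ij}\Delta(X_i,Y_j'), \tag{5.2}$$

where $\gamma$ ranges over nonnegative matrices with row sums $1/n$ and column sums $1/n'$. By (5.1), the minimum is nonnegative and at most

$$\tfrac12W_2^2(\lambda_n,\lambda'_{n'})\le W_2^2(\lambda_n,\lambda)+W_2^2(\lambda'_{n'},\lambda).$$

Since $H_\lambda(t)\le H_\mu(t/2)+H_\nu(t/2)$, we have $\Lambda(\lambda)\le4L$. By Theorem 1, the expected minimum is at most $CL(n^{-1/2}+n'^{-1/2})$.

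It remains to treat the linear terms. For independent pairs $(X,Y)$ and $(X',Y')$ with law $\pi$, (1.3) gives

$$\varphi(X')-\varphi(X)\le|X'-Y|^2-|X-Y|^2\le|X'-Y|^2\quad\text{a.s.}$$

Minkowski's inequality, applied to $|X|^2=\int_0^\infty2t\,\mathbf 1_{|X|>t}\,dt$, gives $(\mathbb E|X|^4)^{1/2}\le2\Lambda(\mu)$, and likewise for $Y$. As $\varphi(X')-\varphi(X)$ is symmetric, it follows that $\varphi\in L^2(\mu)$ and

$$\operatorname{Var}\varphi(X)=\mathbb E\big(\varphi(X')-\varphi(X)\big)_+^2\le\mathbb E|X'-Y|^4\le16L^2.$$

The same bound holds for $\psi(Y)$. Also $W_2^2(\mu,\nu)=\int\varphi\,d\mu-\int\psi\,d\nu$. So the linear terms in (5.2) differ from $W_2^2(\mu,\nu)$ by at most $4L(n^{-1/2}+n'^{-1/2})$ in expected absolute value. ∎

## 6. Proof of Theorem 3

For $p=1$ we have $W_1=\zeta_1$ by Kantorovich–Rubinstein duality. Let $p=\ell+\alpha>1$, so that $\ell\ge1$.

**Upper bound.** Apply Proposition 4 with $m=\ell+1$. Put $b=a_\ell/a_{\ell+1}\le1$. Fix $x\ne y$ and let $s=|x-y|$.

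If $s\ge b\rho(x)/2$, then $\rho(x)$ and $\rho(y)$ are at most $3s/b$. So (2.2) with $k=\ell$ gives

$$\|\nabla^\ell f(x)-\nabla^\ell f(y)\|\le C_p\,a_\ell\,(s/b)^\alpha. \tag{6.1}$$

If $s<b\rho(x)/2$, then $\rho\ge\rho(x)/2>s/b$ on the segment $[x,y]$. Since $\alpha\le1$, (2.2) with $k=\ell+1$ bounds the same difference by $C_p\,a_{\ell+1}(s/b)^{\alpha-1}s$. This is again (6.1).

For both $\ell=1$ and $\ell\ge2$ we have $a_\ell b^{-\alpha}=d^{(p-2)_+/2}$. By (2.1),

$$W_p^p(\mu,\nu)\le h^p+C_p\,d^{(p-2)_+/2}\zeta_p(\mu,\nu).$$

Now let $h\to0$.

**Lower bound.** Let $\mu_0$ and $\nu_0$ be the $\mathrm{Binomial}(\ell+1,\frac12)$ law conditioned on being even and odd, respectively. For $F\in C^\ell(\mathbb R)$, the integral $\int F\,d(\mu_0-\nu_0)$ is $\pm2^{-\ell}$ times the $(\ell+1)$-st finite difference of $F$ at $0$. That difference equals

$$\int_{[0,1]^\ell}\big[F^{(\ell)}(1+s_1+\dots+s_\ell)-F^{(\ell)}(s_1+\dots+s_\ell)\big]\,ds.$$

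Hence $\zeta_p(\mu_0,\nu_0)\le1\le W_p^p(\mu_0,\nu_0)$. Placing these measures on a line in $\mathbb R^d$ settles the case $p\le2$.

For $p>2$, take product measures. Replacing one coordinate at a time gives $\zeta_p(\mu_0^{\otimes d},\nu_0^{\otimes d})\le d$. Points of the two supports differ by at least $1$ in every coordinate, so $W_p^p(\mu_0^{\otimes d},\nu_0^{\otimes d})\ge d^{p/2}$. The best constant is therefore at least $d^{(p-2)/2}$. ∎
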